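\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amsfonts}
\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{conj}{Conjecture}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{claim}[lemma]{Claim}
\newcommand{\qed}{\hspace*{\fill} \rule{7pt}{7pt}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ent}{\mathbf{H}}

\title{Ruzsa's Genus Conjecture Holds Asymptotically for Almost All Linear Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ruzsa proved in 1993 that a subset of $\{1,\ldots,n\}$ with only trivial solutions to a translation invariant equation of genus $g$ has size $O(n^{1/g})$, and asked whether the exponent $1/g$ is always correct. We prove that it is correct, up to any prescribed error, for all equations of genus $g$ whose coefficients avoid a fixed hypersurface. In particular, for almost all invariant equations in $s$ unknowns with large coefficients there are solution-free sets of size $n^{1-\eta}$, where $\eta$ tends to $0$ as the coefficients grow. The general lower bound known before was of order $n^{1/(s-1)}$.

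We also find, to the same precision, the optimal exponent in the arithmetic removal lemma for these equations. It is $s+\max\{\kappa-2,\frac{s-2g}{g-1}\}$ when $g\geq 2$, where $\kappa$ is the size of the largest of the $g$ zero-sum classes of coefficients, and it tends to infinity when $g=1$. This addresses a question of Shapira.
\end{abstract}

\section{Introduction}\label{intro}

A removal lemma says that an object with few copies of a fixed pattern can be cleared of that pattern by a small change. The first such result was the triangle removal lemma of Ruzsa and Szemer\'edi \cite{RuS}. Green \cite{Green} found its arithmetic counterpart for one linear equation. His conjecture that it extends to systems of equations was proved by Shapira \cite{Sh} and, independently, by Kr\'al', Serra and Vena \cite{KSV}. Over the integers these proofs give bounds of tower type or worse, whereas for $x+y=z$ in a vector space over a fixed finite field the bound is polynomial \cite{FL}. Shapira \cite{Sh} asked when the bound over the integers is polynomial. He pointed out that the question is open for a single equation, and that it leads to a problem of Ruzsa on solution-free sets. These two problems are the subject of this paper.

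Throughout, $L$ denotes an equation $a_1x_1+\cdots+a_sx_s=b$ with non-zero integer coefficients $a_i$. A set $S\subseteq[n]=\{1,\ldots,n\}$ is {\em $\epsilon$-far} from being $L$-free if at least $\epsilon n$ of its elements have to be deleted to destroy all the solutions of $L$ in $S$.

\begin{definition}[Removal Exponent]\label{defexp}
The {\em removal exponent} $C(L)$ is the infimum of the numbers $C$ for which there is $c>0$ with the following property. For every $\epsilon>0$ and all large enough $n$, every $S\subseteq[n]$ that is $\epsilon$-far from being $L$-free contains at least $c\epsilon^Cn^{s-1}$ solutions of $L$. If there is no such $C$ then $C(L)=\infty$.
\end{definition}

The main case is that of {\em invariant} equations, those with $b=0$ and $\sum_i a_i=0$. Here each element of $S$ is a solution by itself, so being $\epsilon$-far just means that $|S|\geq\epsilon n$. Call a non-empty set $I\subseteq[s]$ a {\em block} if $\sum_{i\in I}a_i=0$. A solution is {\em trivial} if every class of equal unknowns is a block. The {\em genus} of $L$ is the largest number of parts in a partition of $[s]$ into blocks. Let $r_L(n)$ be the size of the largest subset of $[n]$ in which $L$ has only trivial solutions. Ruzsa \cite{R} proved that $r_L(n)=O(n^{1/g})$ for every equation of genus $g$. He raised the following as a question, and it is now known as his genus conjecture.

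\begin{conj}[Ruzsa \cite{R}]\label{ruzsaconj}
Every invariant equation of genus $g$ satisfies $r_L(n)=n^{1/g-o(1)}$.
\end{conj}

The conjecture is known in few cases. Behrend's construction \cite{B} proves it for {\em convex} equations, where one coefficient has sign opposite to all the others. It also holds for the equations defining $B_g$ sets, and for equations of genus two in four unknowns \cite{R}. For a general equation the greedy algorithm gives $r_L(n)=\Omega(n^{1/(s-1)})$. For non-convex equations of genus one in four unknowns Ruzsa obtained the exponent $1/2$ under a condition on the coefficients, and asked for an improvement in the case $x+3y=2z+2w$; see also \cite[Problem 16]{G100}. The exponent $1/2$ was exceeded only very recently, by Hametner and Solymosi \cite{HS} and, for some other equations, by Gyarmati \cite{Gy}.

Nearly optimal exponents are known for certain equations with large coefficients. Alon, Fischer and Szegedy \cite{AFS} and Wei, Zhang and Ge \cite{WZG} obtained them for coefficients of a special shape, and Ko\'sciuszko \cite{K} obtained them for random symmetric equations, which is the case $s=2g$. In another direction, Shapira \cite{Sh06} extended Behrend's construction to almost all invariant {\em systems} that have sufficiently many equations.

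Our main result covers every genus, every number of unknowns and every pattern of signs. The only assumption is that the coefficients satisfy no small polynomial relation.

\begin{definition}[Generic Equation]\label{defgen}
Let $I_1,\ldots,I_g$ be a partition of $[s]$ into blocks of an invariant equation $L$. Let $i_j$ be the largest index in $I_j$, let $J=[s]\setminus\{i_1,\ldots,i_g\}$ and put $r=|J|=s-g$. We say that $L$ is {\em $D$-generic}, with these $g$ blocks, if the point $a_J=(a_i)_{i\in J}$ is not a zero of any non-zero integer polynomial in $r$ variables which has degree at most $D$ in each variable and coefficients of absolute value at most $2^D$.
\end{definition}

The point $a_J$ determines $L$, and the excluded points lie on one hypersurface, which depends only on $r$ and $D$. For a set $I\subseteq[s]$, the sum $\sum_{i\in I}a_i$ is a linear form in $a_J$ with coefficients in $\{-1,0,1\}$. This form is identically zero only if $I$ is a union of some of the $I_j$. Hence a generic equation has genus exactly $g$, and its trivial solutions are exactly those that are constant on each $I_j$.

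\begin{theo}[Main Result]\label{maintheo}
Let $L$ be a $D$-generic equation with $s$ unknowns and $g$ blocks, where $D>2s$. Then for all large enough $n$,
$$
n^{(1-2s/D)/g}\leq r_L(n)\leq O(n^{1/g})\;.
$$
\end{theo}

\begin{coro}\label{coroall}
Fix $g\geq1$ and $s\geq2g$. Among the invariant equations with $s$ unknowns, genus $g$ and coefficients in $[-H,H]$, all but an $O(H^{-1/2})$ fraction satisfy $r_L(n)\geq n^{1/g-\eta}$ for all large enough $n$, where $\eta=O\big((\log H)^{-1/(s-g+1)}\big)$.
\end{coro}

Our second result concerns removal. Gir\~ao, Hurley, Illingworth and Michel \cite{GHIM} showed that equations of genus at least two obey a polynomial bound. We find the best exponent that can be guaranteed from the sizes of the blocks, and show that generic equations come arbitrarily close to it.

\begin{theo}\label{removaltheo}
Let $L$ be an invariant equation of genus $g$ in $s\geq3$ unknowns. Fix a partition of $[s]$ into $g$ blocks and let $\kappa$ be the size of the largest one. For $g\geq2$ put
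$$
\gamma=s+\max\Big\{\kappa-2,\;\frac{s-2g}{g-1}\Big\}\;.
$$
\begin{enumerate}
\item If $g\geq2$ then $C(L)\leq\gamma$.
\item Suppose that $L$ is $D$-generic, where $D>2s$. If $g\geq2$ then $C(L)\geq(1-2s/D)\gamma$. If $g=1$ then $C(L)\geq(s-2)D/(2s)$.
\end{enumerate}
\end{theo}

For example, the removal exponent of a generic equation of genus two is $2s-4$, up to an error that vanishes as $D$ grows. In genus one, no single polynomial bound holds for a positive proportion of the equations.

The remaining equations, such as the equation $x+y=z$ that is singled out in \cite{Sh}, are easier. They can be handled by the standard multicolored form of Behrend's construction, and we include the argument to complete the picture.

\begin{theo}\label{noninv}
Let $L$ be an equation in $s\geq3$ unknowns which is not invariant, has an integer solution, and has coefficients of both signs. Then $C(L)=\infty$.
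\end{theo}

We stress that we do not prove Conjecture \ref{ruzsaconj} itself. A fixed equation over the integers is $D$-generic only for finitely many $D$, so for that equation the loss in Theorem \ref{maintheo} is a positive constant. In particular, we obtain nothing new for $x+3y=2z+2w$.

Section \ref{overview} states a lemma over prime fields, derives from it Theorem \ref{maintheo}, Corollary \ref{coroall} and the second part of Theorem \ref{removaltheo}, and explains the idea behind it. The lemma is proved in Section \ref{secmain}. Section \ref{secremoval} proves the first part of Theorem \ref{removaltheo}, and Theorem \ref{noninv}. Section \ref{concluding} lists some further remarks and questions.

\section{Proof Overview}\label{overview}

The construction takes place in the field $\F_q$, where $q$ is prime. Blocks and trivial solutions are defined there as before. Definition \ref{defgen} also carries over, with the polynomials now required not to vanish in $\F_q$. A $D$-generic equation over the integers is $D$-generic over $\F_q$ for all large primes $q$, because only finitely many polynomials are involved.

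We prove a little more than Theorem \ref{maintheo} needs. The following lemma allows us to control only some of the blocks, in return for a larger set. This is needed for Theorem \ref{removaltheo}.

\begin{lemma}\label{mainlemma}
Let $D>2s$, and let $L$ be a $D$-generic equation over $\F_q$ with $s$ unknowns and $g$ blocks. Color the blocks with $t\leq g$ colors. Then there is a set $A\subseteq\F_q$ of size
$$
|A|\geq q^{(1-(2s-1)/D)/t-o(1)}
$$
such that every solution of $L$ in $A$ is constant on each block whose color is not shared with another block. The term $o(1)$ tends to $0$ as $q\to\infty$, at a rate that depends only on $s$ and $D$.
\end{lemma}

\paragraph{Proof of Theorem \ref{maintheo}:}
Take a prime $q\in[n/2,n]$ and apply Lemma \ref{mainlemma} with $t=g$, giving each block its own color. Represent the elements of $A$ by integers in $[q]$. An integer solution is also a solution modulo $q$, so it is constant on each block and hence trivial. For large $n$ the set has at least $n^{(1-2s/D)/g}$ elements.

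The upper bound is Ruzsa's, and for generic equations its proof is immediate. Suppose that $A\subseteq[n]$ has only trivial solutions, and that $y,z\in A^g$ satisfy $\sum_j a_{i_j}y_j=\sum_j a_{i_j}z_j$. Setting $x_{i_j}=y_j$, and $x_i=z_j$ for the other $i\in I_j$, gives a solution. It must be constant on each block, so $y=z$. The sums $\sum_j a_{i_j}y_j$ are therefore distinct, and $|A|^g=O(n)$. $\qed$

\paragraph{Proof of Corollary \ref{coroall}:}
Put $r=s-g$, and let $D$ be the largest integer with $(D+2)^{r+1}\leq\frac13\log_2H$. The number of polynomials in Definition \ref{defgen} is at most $2^{(D+2)^{r+1}}\leq H^{1/3}$. Each of them vanishes at no more than $rD(2H+1)^{r-1}$ integer points of $[-H,H]^r$. So, for each of the boundedly many partitions of $[s]$ into $g$ parts, only $O(H^{r-1/2})$ equations with these blocks fail to be $D$-generic.

Now fix one partition into $g$ parts of size at least two. The points $a_J\in[1,H/s]^r$ give $\Omega(H^r)$ equations with coefficients in $[-H,H]$. Almost all of them are generic, and so have genus exactly $g$. The exceptional fraction is thus $O(H^{-1/2})$, and Theorem \ref{maintheo} applies to all the other equations. $\qed$

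\bigskip

Over prime fields the loss in the exponent disappears.

\begin{theo}\label{fieldtheo}
Fix a partition of $[s]$ into $g$ parts of size at least two. For all but an $o(1)$ fraction of the equations over $\F_q$ which have these parts as blocks, the largest subset of $\F_q$ with only trivial solutions has size $q^{1/g-o(1)}$.
\end{theo}

\paragraph{Proof:}
For fixed $D$ and $q>2^D$, each polynomial of Definition \ref{defgen} is non-zero modulo $q$. Hence only an $O(1/q)$ fraction of the equations fail to be $D$-generic. For the others, Lemma \ref{mainlemma} gives a lower bound, and the counting argument above gives $|A|^g\leq q$. Now let $D$ tend to infinity slowly with $q$. $\qed$

\paragraph{Proof of Theorem \ref{removaltheo}, part 2:}
Suppose that for every large prime $q$ there is a set $A\subseteq\F_q$ of size at least $q^\omega$ with at most $q^\beta$ solutions of $L$, where $\omega<1$. For large $n$ let $S$ consist of the elements of $[n]$ whose residue lies in $A$. Then $|S|\geq\frac12q^{\omega-1}n$. A solution in $S$ is determined by $s-1$ of its entries, so $S$ has at most $q^\beta(2n/q)^{s-1}$ solutions. Letting $q\to\infty$ we get
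\begin{equation}\label{lift}
C(L)\geq\frac{s-1-\beta}{1-\omega}\;.
\end{equation}

Put $\eta=2s/D$. First give each block its own color, and pass to a subset of the set from Lemma \ref{mainlemma} of size $\lceil q^{(1-\eta)/g}\rceil$. It has $|A|^g\leq q$ solutions, so (\ref{lift}) gives
$$
C(L)\geq\frac{g(s-2)}{g-1+\eta}\;.
$$
For $g=1$ this is the required bound. For $g\geq2$ it is at least
$$
(1-\eta)\frac{g(s-2)}{g-1}=(1-\eta)\Big(s+\frac{s-2g}{g-1}\Big)\;.
$$

Next, for $g\geq2$, give one color to a block of size $\kappa$ and a second color to all the others. Pass to a subset $A$ of size $\lceil q^{(1-\eta)/2}\rceil$. In a solution, the unknowns of the first block are equal. The other $s-\kappa$ unknowns then satisfy a linear equation of their own. So there are at most $|A|\cdot|A|^{s-\kappa-1}\leq q^{(s-\kappa)/2}$ solutions, and (\ref{lift}) gives
$$
C(L)\geq\frac{s+\kappa-2}{1+\eta}\geq(1-\eta)(s+\kappa-2)\;.
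$$
Together the two bounds give $C(L)\geq(1-\eta)\gamma$. $\qed$

\subsection{Overview of the Proof of Lemma \ref{mainlemma}}

Behrend's argument depends on signs. A point of a sphere is not a convex combination of other points of that sphere, but it can be an affine combination of them. Our observation is that a suitably chosen set of numbers cannot detect the signs of generic coefficients.

Take one block, and write the equation as $\sum_{i<s}a_i(x_i-x_s)=0$. Restrict the unknowns to be of the form $P(a_1,\ldots,a_{s-1})$, where $P$ is an integer polynomial of bounded degree with bounded coefficients. By genericity, a solution $x_i=P_i(a_1,\ldots,a_{s-1})$ comes from a polynomial identity
$$
\sum_{i<s}T_i\,(P_i-P_s)=0\;.
$$
We are free to evaluate this identity anywhere. At a point with positive coordinates it is a convex equation, whatever the signs of the $a_i$ were. Behrend's argument, applied at enough such points, then forces the $P_i$ to coincide.

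It remains to make the set large. Multiplication by $T_i$ shifts the coefficients of a polynomial without enlarging them, and it hardly changes a large box of monomials. So the left hand side above takes only slightly more values than a single $P$ does. A random linear map therefore packs many independent copies of this set of polynomials into $\F_q$ almost perfectly. When there are several blocks, we keep one residue class of monomials. Blocks of different colors then act on disjoint sets of monomials, and their equations separate.

Several ingredients have earlier sources. Reading one large coefficient as the base of an expansion is the idea behind the constructions of \cite{AFS,WZG}. Boxes of polynomials are the usual examples for sums of transcendental dilates \cite{KL,CL}. Passing to a cyclic group by a random map is a form of Ruzsa's modelling argument. Quadratic statistics summed over many digits go back to Behrend, and a general form of this device is used in \cite{HS}. The step we believe to be new is the evaluation of the identity at points other than the true coefficients.

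\section{Proof of Lemma \ref{mainlemma}}\label{secmain}

We keep the notation $I_j$, $i_j$, $J$ and $r$ of Definition \ref{defgen}, and work in the ring $\Z[T]$ with variables $T_i$, $i\in J$. Identify the colors with the residues modulo $t$. For $i\in J$ let $\chi(i)$ be the color of the block containing $i$. The {\em weight} of a monomial $\prod_{i\in J} T_i^{e_i}$ is $\sum_{i\in J}\chi(i)e_i$ modulo $t$.

There are $D^r$ monomials in which every exponent is less than $D$. At least $D^r/t$ of them have the same weight $w$, and we let $\mathcal{E}$ be the set of these. Put $M=\lfloor 2^D/r\rfloor$ and define two finite sets of polynomials:
\begin{itemize}
\item $\Omega$ consists of the combinations of the monomials in $\mathcal{E}$ with coefficients in $\{0,\ldots,M-1\}$.
\item $W$ consists of the integer polynomials of degree at most $D$ in each variable whose coefficients have absolute value at most $r(M-1)$.
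\end{itemize}
Since $\log_2M\geq D-\log_2(2r)\geq D-r$ and $2r(M-1)+1\leq2^{D+1}$, we have
\begin{equation}\label{sizes}
\log_2|\Omega|\geq\frac{D^r(D-r)}{t}\;,\qquad \log_2|W|\leq(D+1)^{r+1}\;.
\end{equation}
Also $r(M-1)\leq2^D$, so by genericity no non-zero member of $W$ vanishes at $a_J$. Set
$$
m=\Big\lfloor\frac{\log_2q}{(D+1)^{r+1}}\Big\rfloor\;,
$$
so that $|W|^m\leq q$. We may assume that $q$ is large, and hence that $m\geq1$. We write elements of $\Z[T]^m$ as $P=(P^1,\ldots,P^m)$.

\begin{claim}\label{model}
There is an additive map $\Phi:\Z[T]^m\to\F_q$ such that $\Phi(T_iP)=a_i\Phi(P)$ for all $i\in J$ and all $P$, and such that $\Phi(R)\neq0$ for every non-zero $R\in W^m$.
\end{claim}

\paragraph{Proof:}
Choose $\lambda_1,\ldots,\lambda_m\in\F_q$ independently and uniformly, and let
$$
\Phi(P)=\sum_{k=1}^m\lambda_kP^k(a_J)\;.
$$
The first property holds for every choice. If $R\in W^m$ is non-zero then some $R^k(a_J)$ is non-zero, so $\Phi(R)=0$ with probability $1/q$. There are at most $q-1$ such $R$, so some choice works for all of them. $\qed$

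\bigskip

The difference of two members of $\Omega^m$ lies in $W^m$, so $\Phi$ is injective on $\Omega^m$. Given $P_1,\ldots,P_s\in\Omega^m$, define for each block
$$
R_j=\sum_{i\in I_j\cap J}T_i\,(P_i-P_{i_j})\;.
$$

\begin{claim}\label{separate}
Suppose that $P_1,\ldots,P_s\in\Omega^m$ and $\sum_{i=1}^s a_i\Phi(P_i)=0$. If no other block has the color of $I_j$, then $R_j=0$.
\end{claim}

\paragraph{Proof:}
Let $R=R_1+\cdots+R_g$. Since $a_{i_j}=-\sum_{i\in I_j\cap J}a_i$ for every $j$, we have
$$
\Phi(R)=\sum_{i=1}^sa_i\Phi(P_i)=0\;.
$$
Each entry of $R$ is a sum of $r$ polynomials, each of degree at most $D$ in every variable and with coefficients of absolute value at most $M-1$. So $R\in W^m$, and Claim \ref{model} gives $R=0$.

If $I_j$ has color $c$, then every monomial of $R_j$ has weight $w+c$. If no other block has color $c$, then no monomial of this weight occurs in any other $R_{j'}$. So $R=0$ forces $R_j=0$. $\qed$

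\bigskip

We now evaluate on the grid $\mathcal{G}=\{1,\ldots,D\}^J$ of positive integer points. For $i\in J$ and $P\in\Omega^m$ let
$$
Q_i(P)=\sum_{k=1}^m\;\sum_{\tau\in\mathcal{G}}\tau_i\,P^k(\tau)^2\;.
$$
This is an integer between $0$ and $Km$, where $K$ depends only on $s$ and $D$. By the pigeonhole principle there is a set $B\subseteq\Omega^m$ on which each of the $r$ functions $Q_i$ is constant, with
\begin{equation}\label{sizeB}
|B|\geq\frac{|\Omega|^m}{(Km+1)^r}\;.
\end{equation}

\begin{claim}\label{convex}
If $P_1,\ldots,P_s\in B$ and $R_j=0$, then $P_i=P_{i_j}$ for all $i\in I_j$.
\end{claim}

\paragraph{Proof:}
Fix $k\in[m]$ and $\tau\in\mathcal{G}$, and write $y_i=P_i^k(\tau)$ and $y=P_{i_j}^k(\tau)$. In the following sums $i$ runs over $I_j\cap J$. Evaluating the $k$th entry of $R_j$ at $\tau$ gives $\sum_i\tau_i(y_i-y)=0$. Therefore
$$
\sum_i\tau_i(y_i-y)^2=\sum_i\tau_i(y_i^2-y^2)-2y\sum_i\tau_i(y_i-y)=\sum_i\tau_i(y_i^2-y^2)\;.
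$$
Summing over $k$ and $\tau$, and using that each $Q_i$ is constant on $B$, we get
$$
\sum_i\sum_{k,\tau}\tau_i\big(P_i^k(\tau)-P_{i_j}^k(\tau)\big)^2=\sum_i\big(Q_i(P_i)-Q_i(P_{i_j})\big)=0\;.
$$
All the $\tau_i$ are positive, so $P_i^k$ and $P_{i_j}^k$ agree on $\mathcal{G}$. They have degree less than $D$ in each variable, so they are equal. $\qed$

\bigskip

Let $A=\Phi(B)$. By Claims \ref{separate} and \ref{convex}, every solution of $L$ in $A$ is constant on each block whose color is not shared. It remains to estimate the size of $A$.

\begin{claim}\label{large}
$|A|\geq q^{(1-(2s-1)/D)/t-o(1)}$.
\end{claim}

\paragraph{Proof:}
We have $|A|=|B|$ and $m=O(\log q)$. By (\ref{sizes}), (\ref{sizeB}) and the definition of $m$,
$$
\frac{\log|A|}{\log q}\geq\frac1t\Big(\frac{D}{D+1}\Big)^{r+1}\Big(1-\frac rD\Big)-o(1)\geq\frac1t\Big(1-\frac{2r+1}{D}\Big)-o(1)\;.
$$
Finally, $r\leq s-1$. $\qed$

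\bigskip

This completes the proof of Lemma \ref{mainlemma}.

\section{Proofs of the Remaining Removal Bounds}\label{secremoval}

\subsection{Equations of genus at least two}

The first part of Theorem \ref{removaltheo} follows from a counting lemma in which no genericity is assumed.

\begin{lemma}\label{counting}
Let $L$ be an invariant equation over $\F_q$ with non-zero coefficients. Let $I_1,\ldots,I_g$ be a partition of $[s]$ into $g\geq2$ blocks, none of which contains a smaller block, and define $\gamma$ as in Theorem \ref{removaltheo}. Then every $A\subseteq\F_q$ of size $\alpha q>0$ contains at least $\alpha^\gamma q^{s-1}$ solutions of $L$.
\end{lemma}

\paragraph{Proof of Theorem \ref{removaltheo}, part 1:}
Let $K=\sum_i|a_i|$ and take a prime $q\in(Kn,2Kn]$. Since $g$ is the genus, none of the $g$ blocks contains a smaller block, and this remains true modulo $q$. A solution modulo $q$ with entries in $[n]$ is an integer solution. Now apply Lemma \ref{counting} to $S$, whose density in $\F_q$ is at least $\epsilon/2K$. $\qed$

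\bigskip

To prove Lemma \ref{counting} we produce a random solution by a short Markov chain on $A^g$, and bound its entropy from below. This is an entropy form of repeated use of the Cauchy--Schwarz inequality, in the spirit of \cite{GHIM}. The work lies in arranging the chain so that the exponent is sharp.

Put $d_j=|I_j|-2$, $\mu=\gamma-s$ and $m=\lceil\mu\rceil$. Thus $d_j\leq m$ for all $j$, and $\sum_jd_j=s-2g\leq(g-1)m$. A {\em schedule} is a sequence $K_1,\ldots,K_m$ of non-empty subsets of $[g]$ such that each $j$ is missing from exactly $d_j$ of them. It is empty if $m=0$.

\begin{claim}\label{schedule}
A schedule exists. If $\mu$ is not an integer then $\mu=m-1+\frac{u}{g-1}$ for an integer $1\leq u\leq g-2$, and there is a schedule in which $K_1$ is any prescribed set of size $g-u$.
\end{claim}

\paragraph{Proof:}
Write down $d_1$ copies of $1$, then $d_2$ copies of $2$, and so on. Deal this list cyclically into $m$ piles. No pile receives the same number twice, and no pile receives more than $g-1$ numbers. The complements of the piles form a schedule.

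If $\mu$ is not an integer then $\mu=\frac{s-2g}{g-1}>\kappa-2$. Hence $\sum_jd_j=(m-1)(g-1)+u$ with $1\leq u\leq g-2$, and $d_j\leq m-1$ for all $j$. These two facts imply that $d_j\geq u\geq1$ for all $j$. Given $K_1$, subtract $1$ from $d_j$ for each of the $u$ indices $j\notin K_1$. Then deal the remaining $(m-1)(g-1)$ numbers into $m-1$ piles as before. $\qed$

\bigskip

Write the coefficients of $I_j$ as $a_{j,1},\ldots,a_{j,d_j+2}$. Given a schedule, define $c^1,\ldots,c^{m+1}\in\F_q^g$ as follows. Let $c^1_j=a_{j,1}$. For $1\leq l\leq m$, let $c^{l+1}_j=c^l_j$ if $j\in K_l$. If $j\notin K_l$, obtain $c^{l+1}_j$ by adding to $c^l_j$ the next unused coefficient of $I_j$. At the end only the last coefficient is unused, so $c^{m+1}_j=-a_{j,d_j+2}$. Each $c^l_j$ is the sum of a non-empty proper subset of the coefficients of $I_j$, so it is non-zero. Note that $c^1$ does not depend on the schedule.

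Let $X^0$ be uniform on $A^g$. For $1\leq l\leq m+1$, choose $X^l$ uniformly among the points of $A^g$ that satisfy
\begin{equation}\label{step}
c^l\cdot X^{l}=c^l\cdot X^{l-1}\;.
\end{equation}
Each $X^l$ is then uniform on $A^g$. Let $Y$ consist of all the entries of $X^0$ and $X^{m+1}$, together with the entries $X^l_j$ for $1\leq l\leq m$ and $j\notin K_l$. Thus $Y$ has $2g+\sum_jd_j=s$ entries. Summing (\ref{step}) over $l$ gives
$$
c^1\cdot X^0+\sum_{l=1}^m(c^{l+1}-c^l)\cdot X^l-c^{m+1}\cdot X^{m+1}=0\;.
$$
This says exactly that $Y$, suitably ordered, is a solution of $L$.

Let $\ent$ denote Shannon entropy and put $h=\log|A|$. For a non-empty $K\subseteq[g]$ let $F_l(K)$ be the entropy of $\sum_{j\in K}c^l_jU_j$, where the $U_j$ are independent and uniform on $A$. Write $F_l=F_l([g])$. As the $c^l_j$ are non-zero, we have
\begin{equation}\label{range}
h\leq F_l(K)\leq\log q\;.
\end{equation}

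\begin{claim}\label{entropy}
$\ent(Y)\geq sh-\log q-\sum_{l=1}^m\big(F_l-F_l(K_l)\big)$.
\end{claim}

\paragraph{Proof:}
By the chain rule,
$$
\ent(X^0,\ldots,X^{m+1})=g(m+2)h-\sum_{l=1}^{m+1}F_l\;.
$$
The entries that are not in $Y$ are those of $Z_l=(X^l_j)_{j\in K_l}$, for $1\leq l\leq m$. Given $Y,Z_1,\ldots,Z_{l-1}$, we know $X^{l-1}$ and the entries of $X^l$ outside $K_l$. By (\ref{step}) we then know $\sum_{j\in K_l}c^l_jX^l_j$. Since $Z_l$ is uniform on $A^{K_l}$, it follows that
$$
\ent(Z_l\mid Y,Z_1,\ldots,Z_{l-1})\leq|K_l|h-F_l(K_l)\;.
$$
Subtract these $m$ inequalities from the first identity. The claim follows from $g(m+2)-\sum_l|K_l|=s$ and $F_{m+1}\leq\log q$. $\qed$

\paragraph{Proof of Lemma \ref{counting}:}
By (\ref{range}), each term $F_l-F_l(K_l)$ is at most $\log q-h=\log(1/\alpha)$. If $\mu$ is an integer, the sum of these terms is therefore at most $\mu\log(1/\alpha)$. We show that the same bound can be reached when $\mu$ is not an integer.

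For independent random variables $U,V,V'$, the data processing inequality gives the well known bound \cite{KV}
$$
\ent(U+V+V')-\ent(U+V)\leq\ent(U+V')-\ent(U)\;.
$$
Let $f_k$ be the average of $F_1(K)$ over the sets $K\subseteq[g]$ of size $k$. Averaging this inequality shows that $f_1,\ldots,f_g$ is a concave sequence. Its end points are $f_1=h$ and $f_g=F_1$. So some set $K_1$ of size $g-u$ satisfies
$$
F_1-F_1(K_1)\leq F_1-f_{g-u}\leq\frac{u}{g-1}(F_1-h)\leq\frac{u}{g-1}\log(1/\alpha)\;.
$$
By Claim \ref{schedule} there is a schedule that starts with this set. For that schedule the sum of the $m$ terms is again at most $\mu\log(1/\alpha)$.

In both cases Claim \ref{entropy} gives
$$
\ent(Y)\geq(s-1)\log q-(s+\mu)\log(1/\alpha)\;.
$$
Since $Y$ is always a solution of $L$ in $A$, there are at least $e^{\ent(Y)}\geq\alpha^\gamma q^{s-1}$ solutions. $\qed$

\subsection{Equations that are not invariant}

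\paragraph{Proof of Theorem \ref{noninv}:}
Call a map $f:[s]\to[s]$ a {\em symmetry} if it is a permutation with $a_{f(i)}=a_i$ for all $i$. We first find an integer solution $z$ of $L$ with distinct entries, such that $\sum_ia_iz_{f(i)}\neq b$ whenever $f$ is not a symmetry.

Suppose that $\sum_ia_iz_{f(i)}=b$ holds on the whole hyperplane defined by $L$. Then there is a number $\lambda$ such that $\lambda b=b$ and $\sum_{i:f(i)=j}a_i=\lambda a_j$ for all $j$. Summing over $j$ gives $\lambda\sum_ia_i=\sum_ia_i$. As $L$ is not invariant, $\lambda=1$. Then $f$ is onto, and so it is a symmetry. Hence every other $f$ excludes only a proper affine subspace of the hyperplane. The same is true of each condition $z_i=z_j$, as $s\geq3$. The integer solutions form a translate of a lattice of full rank in the hyperplane, so a suitable $z$ exists. Fix an integer $Q$ larger than all the numbers $|z_i-z_j|$ and $|\sum_ia_iz_{f(i)}-b|$.

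Let $w=(1,\ldots,1,1-s)$, $P=\prod_ia_i$ and $c_i=w_iP/a_i$, so that $\sum_ia_ic_i=0$. Let $q$ be a large prime. By Behrend's construction \cite{B} there is a set $U\subseteq[1,q/s]$ of size $qe^{-O(\sqrt{\log q})}$ in which $\sum_iw_iu_i=0$ forces all the $u_i$ to be equal. The same then holds modulo $q$. For large $n$ let $S=S_1\cup\cdots\cup S_s$, where
$$
S_i=\{x\in[n]~:~x\equiv z_i+Qc_iu \pmod{Qq}\ \mbox{ for some } u\in U\}\;.
$$

Consider a solution with $x_i\in S_{f(i)}$. Reducing modulo $Q$ shows that $f$ is a symmetry, so after permuting the unknowns we have $x_i\in S_i$. Let $u_i\in U$ correspond to $x_i$. Reducing modulo $Qq$ gives $P\sum_iw_iu_i\equiv0\pmod q$, so the $u_i$ are equal. Thus $S$ has at most
$$
s!\,|U|\,(2n/q)^{s-1}=O(n^{s-1}/q)
$$
solutions.

On the other hand, as the coefficients have both signs, there are positive integers $v_i$ with $\sum_ia_iv_i=0$. For $u\in U$ and an integer $y$, the numbers
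$$
x_i=z_i+Qc_iu+Qqv_iy
$$
solve $L$. They all lie in $[n]$ for $\Omega(n/q)$ values of $y$. The value of $x_i$ determines $i$, by reduction modulo $Q$, then $u$, by reduction modulo $q$, and then $y$. So these solutions are pairwise disjoint. It follows that $S$ is $\epsilon$-far from being $L$-free, with $\epsilon=\Omega(|U|/q)\geq e^{-O(\sqrt{\log q})}$. As $q\to\infty$, the quantity $1/q$ is smaller than every fixed power of $\epsilon$, so $C(L)=\infty$. $\qed$

\section{Concluding Remarks and Open Problems}\label{concluding}

\begin{itemize}

\item For a single equation, Theorems \ref{removaltheo} and \ref{noninv} and Behrend's construction decide whether the removal exponent is finite in all non-degenerate cases but one. That case consists of the non-convex invariant equations of genus one. We do not know a single such equation with $C(L)<\infty$, nor a single one with $C(L)=\infty$. Theorem \ref{removaltheo} shows that a proof of finiteness cannot give a bound that depends only on the number of unknowns and on the signs of the coefficients.

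\item The method also applies to thin families of equations, provided the family becomes convex at some real value of its parameters. Consider
$$
x+(2t-1)y=tz+tw\;,
$$
which is Ruzsa's equation when $t=2$. Use polynomials in one variable $T$, of degree less than $D$ and with coefficients in $\{0,\ldots,M-1\}$, where $M=\lfloor t/3\rfloor$. The polynomial $(P_x-P_y)+T(2P_y-P_z-P_w)$ has coefficients smaller than $t$ in absolute value, so it is zero if it vanishes at $t$. It takes at most $(6M)^{D+1}$ values. At $0<T<1/2$ the equation expresses $x$ as a convex combination of $y,z,w$. Repeating Section \ref{secmain} with $D$ rational points of this interval in place of $\mathcal{G}$, and letting $D$ grow, gives $r_L(n)\geq n^{1-O(1/\log t)}$ for every large $t$. It would be interesting to understand the algebraic families whose real points all stay away from the convex equations.

\item Ruzsa \cite{R} also considered sets that only avoid solutions in {\em distinct} integers. For equations of genus at least two such sets have size $O(\sqrt n)$ \cite{GHIM}. Lemma \ref{mainlemma} with two colors gives sets of size $n^{1/2-s/D}$ for every $D$-generic equation of genus at least two. So the exponent $1/2$ is asymptotically correct for almost all equations of each such genus.

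\item Corollary \ref{coroall} loses a power of $1/\log H$ in the exponent, and Conjecture \ref{ruzsaconj} asserts that no loss is needed. By Theorem \ref{maintheo}, all the equations with given blocks that miss the conjectured exponent by more than a fixed amount lie on one hypersurface. Is there any equation that misses it at all? The equation $x+3y=2z+2w$ remains the natural test case.

\end{itemize}

\end{document}
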